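\documentclass[12pt]{amsart}
\usepackage{amssymb, amsfonts, amsthm, amsmath}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Haus}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\udim}{\overline{\dim}_H\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\erf}{erf}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\begin{document}

\title{Bourgain's constant for caloric measure}
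\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Badger and Genschaw proved that, under a regularity hypothesis on the boundary, caloric measure on a domain in $\RR^n\times\RR$ has upper parabolic Hausdorff dimension at most $n+2-\beta_n$ for an unspecified $\beta_n>0$. We show that the optimal constant satisfies $3/4<\beta_n<1$ in every dimension. In one direction, caloric measure on an arbitrary domain, regular or not, is carried by a set of dimension less than $n+8/(2e+1)=n+1.2429\ldots$, and by a set of dimension at most $2+1/7$ when $n=1$. In the other direction, for every $n\geq 1$, we construct a domain on which the upper dimension of caloric measure exceeds $n+1$. Thus, the analogue of the Jones--Wolff theorem fails for the heat equation, even with one space variable, and the caloric and harmonic Bourgain constants differ when $n=1$ and $n=2$. This answers a question of Badger and Genschaw in the negative.
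\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Release a Brownian particle from a point $z$ of a domain $\Omega\subset\RR^{n+1}=\RR^n\times\RR$ and let its clock run backwards. The place and time at which the particle first leaves $\Omega$ are distributed according to the \emph{caloric measure} $\omega^z_\Omega$. Integration against these measures solves the Dirichlet problem for the heat equation, just as integration against harmonic measure solves it for Laplace's equation. The caloric setting allows a greater variety of behavior, because the walls of a space-time domain may move, appear, and disappear.

This paper concerns the size of the smallest sets that carry caloric measure. We measure size with the parabolic distance
\begin{equation}\label{e:dist}
\dist((x,t),(x',t'))=\max\{|x-x'|,|t-t'|^{1/2}\},
\end{equation}
for which $\RR^{n+1}$ has Hausdorff dimension $n+2$ and the lateral boundary of a smooth cylinder has dimension $n+1$. The \emph{upper Hausdorff dimension} $\udim\mu$ of a measure $\mu$ is the least dimension of a Borel set of full measure. (On unbounded domains, we discard any mass at infinity.) Badger and Genschaw \cite[Theorem 1.1]{BG} proved that
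\[
\udim\omega^z_\Omega\leq n+2-\beta_n
\]
for some $\beta_n>0$, provided that the irregular points of the essential boundary of $\Omega$ form a polar set. Following them, we let $\beta_n$ denote the largest constant with this property. Their proof gives no explicit value, and its parameters degenerate as $n\rightarrow\infty$. Our main theorem removes the regularity hypothesis and estimates $\beta_n$ from both sides.

\begin{theorem}[extremal dimension of caloric measure]\label{main}
For $n\geq 1$, put
\begin{equation}\label{e:constants}
D_n=\Big(1+\frac1n\Big)^{n+1}-\Big(1+\frac1n\Big)\quad\text{and}\quad \alpha_n=\frac{8}{2D_n+3}.
\end{equation}
\begin{enumerate}
\item For every domain $\Omega\subsetneq\RR^{n+1}$ and every $z\in\Omega$,
\[
\udim\omega^z_\Omega\leq n+\alpha_n<n+\frac{8}{2e+1}<n+\frac54.
\]
\item There is an absolute constant $\sigma>0$ such that for every $n\geq1$, some bounded domain $\Omega\subset\RR^{n+1}$ and pole $z\in\Omega$ satisfy
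\[
\udim\omega^z_\Omega\geq n+1+\sigma.
\]
The irregular points of the essential boundary of this domain form a polar set.
\end{enumerate}
\end{theorem}

\begin{remark}[reading Theorem \ref{main}]
Part (i) says that caloric measure always loses more than three quarters of a dimension, however large $n$ is. It covers the domains of Taylor and Watson \cite{TW85} in which irregular points have positive caloric measure, which were excluded in \cite{BG}. Part (ii) says that the loss can be smaller than it is for a smooth cylinder. The first values in \eqref{e:constants} are $\alpha_1=8/7$ and $\alpha_2=32/27$. In particular, with one space variable, the supremum of $\udim\omega^z_\Omega$ lies in $(2,2+1/7]$. We do not determine $\beta_n$ exactly, and we have not computed a value of $\sigma$.
\end{remark}

The corresponding problem for harmonic measure has a longer history. Let $n-b_n$ denote the supremum of the upper dimensions of harmonic measures in $\RR^n$. Trivially $b_1=1$. Jones and Wolff \cite{JW} proved $b_2=1$, Bourgain \cite{Bourgain} proved $b_n>0$, and Wolff \cite{Wolff} (also see \cite{LVV}) built snowflake domains showing that $b_n<1$ when $n\geq3$. Explicit lower bounds that tend to zero with $n$ were obtained from Bourgain's method in \cite{BG24,ABG}. Very recently, Colbrook and Sadeghi \cite{CS} and, independently, Badger and Jain \cite{BJ} proved that $b_n>1-e^{-2}=0.8646\ldots$ for all $n$; the second paper obtains a uniform margin. Cylindrical domains show that $\beta_n\leq b_n$ \cite[\S6]{BG}, so none of these lower bounds passes to $\beta_n$. On cylinders they are stronger than Theorem \ref{main}(i). On general space-time domains, we know of no earlier improvement of \cite{BG}.

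For $n\geq 3$, domains as in Theorem \ref{main}(ii) can be obtained from cylinders over Wolff snowflakes. The new cases are $n=1$ and $n=2$, where no cylinder is an example. They give a negative answer to the closing question of \cite{BG}, which asks whether $\beta_n=b_n$. For time-varying domains in one space variable that exhibit the opposite behavior, with caloric measure carried by a set of small dimension, see Bousch and Heurteaux \cite{BH}.

We prove Theorem \ref{main}(i) in \S\ref{sec:upper}. The outline comes from Colbrook and Sadeghi's proof of the preliminary bound $b_n\geq2/3$ \cite[\S\S2--3]{CS}: smooth the potential, touch it with paraboloids as in Savin \cite{Savin}, integrate the localized area formula over all openings, and compare the result with an entropy identity. From Badger and Jain \cite{BJ}, we take the idea of weighting the contacts by an envelope that is differentiated in its scale parameter. We also adapt their argument that the Green function vanishes on the relevant set without boundary regularity. The time derivative enters the count of contacts as an additional factor, as it does in the parabolic Aleksandrov--Bakelman--Pucci estimate \cite{Tso}. The sharper bounds in \cite{CS,BJ} depend on a formula for the dimension in terms of the curvature of level sets of the potential $v$. For the heat equation, that formula acquires the uncontrolled term $\int v_t\log|\nabla v|$. We avoid it by touching $\sqrt v$ instead of $v$, with a weight that reduces the problem to a scalar inequality (Lemma \ref{l:scalar}).

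We prove Theorem \ref{main}(ii) in \S\ref{sec:example}. As in Wolff's construction, the starting point is a modification of a flat boundary that lowers $\int g\log g$, where $g$ is the boundary flux. Our modification is specific to the heat equation: a wall with heat on only one side is removed for a moment and then restored (Lemma \ref{l:gap}). We pass from this computation to a self-similar set by an $L^q$ estimate, which requires neither a boundary Harnack principle nor an ergodic theorem. (For a different passage to self-similar sets in the harmonic case, see \cite[Theorem 1.3]{CS}.) In \S\ref{sec:constants}, we collect the consequences for $\beta_n$ and $b_n$.

\section{Preliminaries I: two tests for dimension}\label{sec:gmt}

Open balls $B(z,r)$, diameters, and Hausdorff measures $\Haus^d$ on $\RR^{n+1}$ always refer to the distance \eqref{e:dist}. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, whose permitted dependence is indicated in context, and we write $a_+=\max\{a,0\}$. Both lemmas in this section are standard; see \cite{Mattila} for background.

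\begin{lemma}[growth on a compact set]\label{l:growth}
Let $\mu$ be a finite Borel measure on $\RR^{n+1}$ carried by a Borel set $G$. If $\udim\mu>d>0$, then there are a compact set $F\subset G$ with $\mu(F)>0$ and a constant $C$ such that $\mu(B(\zeta,r))\leq Cr^d$ for all $\zeta\in F$ and $r>0$.
\end{lemma}

\begin{proof}
Let $G_j$ be the closed set of all $\zeta$ such that $\mu(B(\zeta,r))\leq jr^d$ for every $r>0$. Outside of $\bigcup_jG_j$, we have $\limsup_{r\downarrow0}r^{-d}\mu(B(\zeta,r))=\infty$. By the $5r$-covering theorem, the set of such points is $\Haus^d$ null, so it cannot carry $\mu$. Hence $\mu(G\cap G_j)>0$ for some $j$, and inner regularity provides $F$.
\end{proof}

\begin{lemma}[moment test]\label{l:moment}
Let $\mu$ be a finite Borel measure on $\RR^{n+1}$, and let $0<r<1<q$ and $d,C>0$. Suppose that for each $k\geq1$, there is a countable family $\mathcal F_k$ of Borel sets whose union carries $\mu$, such that every set of diameter at most $r^k$ meets at most $C$ members of $\mathcal F_k$ and
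\[
\sum_{Q\in\mathcal F_k}\mu(Q)^q\leq C\,2^{-k}r^{kd(q-1)}.
\]
Then $\mu\ll\Haus^{d+\sigma}$ for every $\sigma>0$ such that $r^{-\sigma(q-1)}<2$.
\end{lemma}

\begin{proof}
Suppose that $\Haus^{d+\sigma}(A)=0$ and let $k_0\geq1$. Cover $A$ by closed sets $A_j$ with $0<\diam A_j\leq r^{k_0}$ and $\sum_j(\diam A_j)^{d+\sigma}\leq1$. At most $r^{-(k+1)(d+\sigma)}$ of these sets have diameter in $(r^{k+1},r^k]$. By H\"older's inequality, the measure of their union is at most a constant times
\[
r^{-k(d+\sigma)(q-1)/q}\big(2^{-k}r^{kd(q-1)}\big)^{1/q}=\big(r^{-\sigma(q-1)}/2\big)^{k/q}.
\]
Sum over $k\geq k_0$ and let $k_0\rightarrow\infty$.
\end{proof}

\section{Preliminaries II: caloric measure and the Green function}\label{sec:heat}

The reflection $t\mapsto-t$ is an isometry for \eqref{e:dist}. \emph{From now on, we apply this reflection, so that particles travel forward in time.} Let $B_t$ be Brownian motion in $\RR^n$ with generator $\Delta$ and $B_0=0$. Its density is
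\[
\Gamma(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}\chi_{\{t>0\}}.
\]
The kernel $\Gamma$ is lower semicontinuous, is smooth away from the origin, and satisfies
\begin{equation}\label{e:kernel}
\Gamma(z)\lesssim \dist(z,0)^{-n}\quad\text{and}\quad \Gamma(x,t)\lesssim |t|\,|x|^{-n-2}.
\end{equation}
The \emph{particle started at $z$} is the process $z+(B_t,t)$, $t\geq0$. A \emph{temperature} is a solution of $u_t=\Delta u$. The symbols $\nabla$, $D^2$, and $\Delta$ involve only the space variables.

We use the following facts from heat potential theory.
\begin{itemize}
\item The measure $\omega^z_\Omega$ is the distribution of the first exit point from $\Omega$ of the particle started at $z$, on the event that it exits. See \cite[Part 2, Chapter IX]{Doob}; for the agreement between the formulations of the Dirichlet problem in \cite{Doob} and in \cite{Watson,BG}, see \cite{Watson15}.
\item A point $\zeta\in\partial\Omega$ is regular if the particle started at $\zeta$ almost surely visits $\RR^{n+1}\setminus\Omega$ at arbitrarily small positive times \cite[Part 2, Chapter IX]{Doob}.
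\item Every $\Haus^n$ null set is polar \cite{TW85}.
\item In the maximum principle for a subtemperature that is bounded above, the boundary inequality may be omitted on a polar set, and in particular on a finite set \cite[Theorem 8.2]{Watson}.
\end{itemize}

Suppose that the pole is $0\in\Omega$, let $\tau$ be the exit time, and write $\omega=\omega^0_\Omega$. We define the \emph{Green function} pointwise on $\{t>0\}$ by
\begin{equation}\label{e:green}
u(z)=\Gamma(z)-\int\Gamma(z-\zeta)\,d\omega(\zeta).
\end{equation}
By Fatou's lemma, $u$ is upper semicontinuous. By the strong Markov property, $u(\cdot,t)$ is a density for $B_t$ on the event $\{\tau\geq t\}$. Together these give $0\leq u\leq\Gamma$ everywhere on $\{t>0\}$. Moreover, $\Delta u-u_t=\omega$ in the sense of distributions on $\{t>0\}$.

The first half of the next proof follows \cite[Proposition 2.1]{BJ}.

\begin{lemma}[large dimension forces rapid decay]\label{l:decay}
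Let $0<\alpha<2$. If $\udim\omega>n+\alpha$, then there are $t_0>0$ and a compact set $F\subset\{t>t_0\}$ such that $\omega(F)>0$ and
\[
u(z)\lesssim\dist(z,F)^\alpha\quad\text{for all }z\in\RR^n\times(t_0,\infty).
\]
\end{lemma}

\begin{proof}
Choose $\gamma\in(\alpha,2)$ with $n+\gamma<\udim\omega$. By Lemma \ref{l:growth}, there are $t_0>0$ and a compact set $F\subset\partial\Omega\cap\{t>2t_0\}$ such that $\omega(F)>0$ and
\begin{equation}\label{e:frostman}
\omega(B(\zeta,r))\lesssim r^{n+\gamma}\quad\text{for all }\zeta\in F,\ r>0.
\end{equation}
Let $\nu$ be the restriction of $\omega$ to $F$ and put $h(z)=\int\Gamma(\zeta-z)\,d\nu(\zeta)$. The measure $\nu$ obeys \eqref{e:frostman} at every center, so \eqref{e:kernel} gives $\int_{B(z,r)}\Gamma(\zeta-z)\,d\nu(\zeta)\lesssim r^\gamma$ uniformly in $z$. Hence $h$ is bounded and continuous on $\RR^{n+1}$. It vanishes at all large times and solves $h_t+\Delta h=0$ in $\Omega$. Optional stopping yields $h(0)=\int h\,d\omega$. By Tonelli's theorem,
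\[
\int u\,d\nu=h(0)-\int h\,d\omega=0.
\]
Replacing $F$ by a compact subset of positive measure, we may assume that $u=0$ on $F$.

For $t>t'>0$, the semigroup property and \eqref{e:green} give
\begin{equation}\label{e:semigroup}
u(x,t)=\int\Gamma(x-y,t-t')u(y,t')\,dy-\int_{\RR^n\times[t',t)}\Gamma((x,t)-\zeta')\,d\omega(\zeta').
\end{equation}
Fix $\zeta=(x,t)\in F$ and $0<r^2<t_0$, and take $t'=t-r^2$. We estimate the last integral on dyadic annuli around $\zeta$, using the first bound in \eqref{e:kernel} inside $B(\zeta,r)$ and the second bound outside. Since $0<\gamma<2$ and $u(\zeta)=0$, it follows from \eqref{e:frostman} that
\begin{equation}\label{e:average}
\int\Gamma_0(y)\,u(y,t-r^2)\,dy\lesssim r^\gamma,\quad\text{where }\Gamma_0(y)=\Gamma(x-y,r^2).
\end{equation}

To convert this into a pointwise bound, let $q=\gamma/\alpha$, let $q'$ be the conjugate exponent, and let $\rho=r/\sqrt{2q'}$. Given $(x_1,t_1)\in B(\zeta,\rho)$, put $\Gamma_1(y)=\Gamma(x_1-y,r^2+t_1-t)$. Because $q'/(r^2+\rho^2)>(q'-1)/r^2$, the Gaussian integral $\int\Gamma_1^{q'}\Gamma_0^{1-q'}$ converges. By scaling, it is bounded in terms of $n$ and $q$. Recall also that $u$ is bounded on $\{t>t_0\}$. Thus, \eqref{e:semigroup}, H\"older's inequality, and \eqref{e:average} give
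\[
u(x_1,t_1)\leq\int\Gamma_1(y)u(y,t-r^2)\,dy\lesssim\Big(\int\Gamma_0(y)u(y,t-r^2)^q\,dy\Big)^{1/q}\lesssim \rho^{\alpha}.
\]
This proves the estimate near $F$. Elsewhere it follows from the boundedness of $u$.
\end{proof}

\section{Contact sets and upper dimension bound}\label{sec:upper}

We begin with the calculus inequality that produces the constant $D_n$. Put
\[
J(y)=(1+y/n)_+^n,\qquad \bar J(y)=\int_0^1J(\theta y)\,d\theta,\qquad c_n=D_n-\tfrac12\bar J(1).
\]
The function $J$ is nondecreasing and $(1+y)_+\leq J(y)\leq e^y$. Hence $3/2\leq\bar J(1)\leq e-1$.

\begin{lemma}[scalar inequality]\label{l:scalar}
Given $g\geq0$ and $h\in\RR$, define for $\epsilon>0$
\[
\Theta(\epsilon)=1-\epsilon g+(1-\epsilon g/2)\,\epsilon h\quad\text{and}\quad
\Lambda^0(\epsilon)=\chi_{\{\epsilon g<2\}}\,\Theta(\epsilon)_+\,J(\epsilon(g-h)).
\]
Then $0\leq\Lambda^0\leq1$ and
\begin{equation}\label{e:scalar}
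\int_0^\infty\big(1-\Lambda^0(\epsilon)\big)\frac{d\epsilon}{\epsilon^2}\geq D_n\,g-c_n\,h.
\end{equation}
\end{lemma}

\begin{proof}
If $a=\epsilon g/2<1$, then $\Theta=(1-a)(1+\epsilon h-a/(1-a))$. Therefore,
\[
\Lambda^0\leq e^{-a}\,e^{\epsilon h-a/(1-a)}\,e^{2a-\epsilon h}\leq1.
\]

Let $H(y)=(1+y/n)_+^{n+1}$. This is a convex $C^1$ function with $H'=(1+1/n)J$, $H'(1)=H(1)$, and $H'(1)-H'(0)=D_n$. On $[0,\infty)$, the function $H''(y)=(n+1)J(y)/(n+y)$ is nondecreasing. Also $H''\geq J$ on $[0,1]$. In particular, $D_n\geq\bar J(1)\geq3/2$ and $c_n>0$. This settles \eqref{e:scalar} when $g=0$ and $h\geq0$.

In every other case, $\Theta$ has exactly one positive root $\epsilon_*$ with $\epsilon_*g<2$. Indeed, $\Theta$ is a polynomial of degree at most two, $\Theta(0)=1$, and $\Theta(2/g)=-1$ if $g>0$. Write
\[
b=g-h,\qquad \xi=\epsilon_*g\in[0,2),\qquad y=\epsilon_*b,
\]
so that $\epsilon_*h=\xi-y$. The equation $\Theta(\epsilon_*)=0$ says that $y=(2-\xi^2)/(2-\xi)$. Since $3\xi^2-4\xi+2>0$, it follows that $y\leq4/3$.

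We have $\Theta(\epsilon)=1-b\epsilon-gh\epsilon^2/2$ and
\[
\frac{d}{d\epsilon}\,\frac{H(b\epsilon)-1}{\epsilon}=\frac{1-(1-b\epsilon)J(b\epsilon)}{\epsilon^2}.
\]
Splitting the integral in \eqref{e:scalar} at $\epsilon_*$, we find that it equals
\[
\mathcal I=\frac{H(y)}{\epsilon_*}-bH'(0)+\frac{gh\epsilon_*}{2}\bar J(y).
\]
Substituting the value of $c_n$ and then minimizing a quadratic in $\xi$, we obtain
\begin{align*}
\epsilon_*(\mathcal I-D_ng+c_nh)&=H(y)-H(1)y+\tfrac12(\xi-y)\big(\xi\bar J(y)-\bar J(1)\big)\\
&\geq H(y)-H(1)y-\frac{\big(y\bar J(y)-\bar J(1)\big)^2}{8\bar J(y)}.
\end{align*}
Thus, it suffices to prove that
\begin{equation}\label{e:one-variable}
H(y)-H(1)y\geq\frac{1}{8\bar J(y)}\Big(\int_y^1J\Big)^2\quad\text{for all }y\leq 4/3.
\end{equation}
For $y\geq0$, the left side equals $\int_y^1(x-y)H''(x)\,dx$ by Taylor's formula.

\emph{Case 1.} Suppose that $0\leq y\leq1$. Since $J$ is nondecreasing and $J\leq e$ on $[0,1]$,
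\[
\int_y^1(x-y)H''(x)\,dx\geq\int_y^1(x-y)J(x)\,dx\geq\frac{1-y}{2}\int_y^1J\geq\frac1{2e}\Big(\int_y^1J\Big)^2.
\]
This suffices, because $2e<8$ and $\bar J(y)\geq1$.

\emph{Case 2.} Suppose that $1\leq y\leq4/3$. The left side of \eqref{e:one-variable} is at least $J(1)(y-1)^2/2$. Since $J(y)\leq e^{1/3}J(1)$ and $\bar J(y)\geq3/2$, the right side is at most $e^{2/3}J(1)^2(y-1)^2/12$. This suffices, because $e^{2/3}J(1)\leq e^{5/3}<6$.

\emph{Case 3.} Suppose that $y<0$. By convexity, the left side of \eqref{e:one-variable} is at least $1+D_n|y|\geq1+\frac32|y|$. The bounds on $J$ give $\bar J(y)\geq1/(1+2|y|)$ and $|y|\bar J(y)\leq1$. Hence the right side is
\[
\frac18\Big(\frac{\bar J(1)^2}{\bar J(y)}+2\bar J(1)|y|+y^2\bar J(y)\Big)\leq\frac{3(1+2|y|)+4|y|+|y|}{8}\leq1+\frac32|y|.\qedhere
\]
\end{proof}

The next proposition limits the rate at which a nonnegative subtemperature can vanish on a set that is charged by its Riesz measure. It makes no reference to a domain.

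\begin{proposition}[maximal order of vanishing]\label{p:order}
Let $u\geq0$ be bounded and upper semicontinuous on $\mathcal U=\RR^n\times(t_0,\infty)$, and suppose that $\mu=\Delta u-u_t$ is a nonnegative measure on $\mathcal U$. Let $F\subset\mathcal U$ be compact with $\mu(F)>0$. If $0<\alpha<2$ and $u\lesssim\dist(\cdot,F)^\alpha$, then $\alpha\leq\alpha_n$.
\end{proposition}

\begin{proof}
We may assume that $u\leq1/2$. Fix $\psi\in C_c^\infty(\mathcal U)$ with $0\leq\psi\leq1$ and $\psi=1$ near $F$. Fix a smooth probability density $\varphi$ supported in $B(0,1)$, and let $\varphi_\rho(x,t)=\rho^{-n-2}\varphi(x/\rho,t/\rho^2)$. Asymptotic notation refers to $\rho\downarrow0$. Constants may depend on all of the preceding data, but not on $\rho$ or on the parameter $\epsilon$ below. Unmarked integrals are over space-time. Put
\[
L=\log(1/\rho),\qquad \epsilon_0=L^{-1/2},\qquad \epsilon_1=\rho^{10},
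\]
\[
v=u*\varphi_\rho+\rho^\alpha,\qquad f=\Delta v-v_t=\mu*\varphi_\rho\geq0,\qquad s=\sqrt v.
\]
For small $\rho$, these functions are smooth on a slab containing $\spt\psi$, and $\rho^\alpha\leq v\leq1$. Define
\[
g=\frac{|\nabla s|^2}{s},\qquad h=s_t,\qquad k=\frac{f}{2s},\qquad A=\frac1{\epsilon_0}+g+|h|+k.
\]
The equation for $v$ becomes
\begin{equation}\label{e:s-equation}
-\Delta s=g-h-k.
\end{equation}
Differentiating the mollifier gives $|\nabla v|\lesssim\rho^{-1}$ and $|D^2v|+|v_t|\lesssim\rho^{-2}$ everywhere. On the $\rho$-neighborhood $F_\rho$ of $F$, the hypothesis improves each of these bounds by a factor of $\rho^\alpha$. Since $s\geq\rho^{\alpha/2}\geq\rho$, we conclude that
\begin{equation}\label{e:sizes}
A+|D^2s|\lesssim\rho^{-5}\ \text{ everywhere},\qquad v\lesssim\rho^\alpha\ \text{ and }\ A\lesssim\rho^{\alpha/2-2}\ \text{ on }F_\rho.
\end{equation}
Note also that $\int_{F_\rho}\psi f\geq\mu(F)$ for small $\rho$ and $\int\psi f\rightarrow\int\psi\,d\mu$.

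For $0<\epsilon\leq1$, define the envelope
\[
w_\epsilon(y,t)=\max_{x\in\RR^n}\Big\{s(x,t)-\frac{|x-y|^2}{2\epsilon}\Big\}.
\]
Then $s\leq w_\epsilon\leq1$, and each maximizer $x$ satisfies $|x-y|\leq\sqrt{2\epsilon}$ and $y=x-\epsilon\nabla s(x,t)$. Let $T_\epsilon(x,t)=(x-\epsilon\nabla s(x,t),t)$. The \emph{contact set} $S_\epsilon$ is the closed set of all $(x,t)$ such that $x$ is a maximizer for $w_\epsilon(T_\epsilon(x,t))$. On $S_\epsilon$, the matrix $I-\epsilon D^2s$ is positive semidefinite and
\[
s(1-\epsilon g/2)=w_\epsilon\circ T_\epsilon>0.
\]
With $\Theta$ and $\Lambda^0$ formed from $g$ and $h$ as in Lemma \ref{l:scalar}, put
\[
\Lambda(\epsilon)=\chi_{S_\epsilon}\,\Theta(\epsilon)_+\det(I-\epsilon D^2s).
\]
The arithmetic-geometric mean inequality and \eqref{e:s-equation} imply that
\begin{equation}\label{e:amgm}
0\leq\Lambda(\epsilon)\leq\chi_{\{\epsilon g<2\}}\,\Theta(\epsilon)_+\,J(\epsilon(g-h-k))\leq\Lambda^0(\epsilon)\leq1.
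\end{equation}
Finally, set
\[
X(\epsilon)=\int\psi s\,(1-\Lambda(\epsilon))\geq0\quad\text{and}\quad Y=2\int_{\epsilon_1}^{\epsilon_0}X(\epsilon)\frac{d\epsilon}{\epsilon^2}.
\]
The proposition follows from three estimates, whose proofs we postpone:
\begin{align}
4\int\psi|\nabla s|^2&\geq\alpha\mu(F)L-O(1),\tag{E1}\label{E1}\\
Y+\int\psi|\nabla s|^2&\leq\log(1/\epsilon_1)\int\psi f+o(L),\tag{E2}\label{E2}\\
Y&\geq2D_n\int\psi|\nabla s|^2+\int\psi f\log\frac{1}{\epsilon_1A}-o(L).\tag{E3}\label{E3}
\end{align}
Indeed, \eqref{E2}, \eqref{E3}, and \eqref{e:sizes} give
\begin{align*}
(2D_n+1)\int\psi|\nabla s|^2&\leq\int\psi f\log A+o(L)\\
&\leq\Big(2-\frac\alpha2\Big)\mu(F)L+5\Big(\int\psi\,d\mu-\mu(F)\Big)L+o(L).
\end{align*}
Insert \eqref{E1}, divide by $L$, and let $\rho\downarrow0$. Then let $\psi$ decrease to $\chi_F$. We obtain $(2D_n+1)\alpha/4\leq2-\alpha/2$, which is the inequality $\alpha\leq\alpha_n$.
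\end{proof}

\begin{proof}[Proof of \eqref{E1}]
Integrate the identity $(\Delta-\partial_t)(v\log v-v)=f\log v+4|\nabla s|^2$ against $\psi$. Because $v\log v-v$ is bounded,
\[
4\int\psi|\nabla s|^2=\int\psi f\log(1/v)+O(1).
\]
We have $\log(1/v)\geq0$ everywhere and $\log(1/v)\geq\alpha L-O(1)$ on $F_\rho$. This proves \eqref{E1}. Since $\log(1/v)\leq\alpha L$, the same identity with a larger cutoff shows that
\begin{equation}\label{e:energy}
\int_\Sigma|\nabla s|^2\lesssim_\Sigma L\quad\text{for each compact set }\Sigma\subset\mathcal U.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of \eqref{E2}]
The function $w=w_\epsilon(y,t)$ is locally Lipschitz in $(y,t,\epsilon)$. At a point of differentiability, every maximizer $x$ satisfies
\[
\nabla w=\frac{x-y}{\epsilon},\qquad w_t=s_t(x,t),\qquad \partial_\epsilon w=\frac12|\nabla s(x,t)|^2.
\]
In particular, the maximizer is unique there, and $w-\epsilon\,\partial_\epsilon w+\epsilon ww_t$ equals the value of $s\,\Theta(\epsilon)$ at $(x,t)$. The Jacobian of $T_\epsilon$ is $\det(I-\epsilon D^2s)$. Thus, for almost every $\epsilon$, the area formula gives
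\begin{equation}\label{e:area}
\int\psi\,(w-\epsilon\,\partial_\epsilon w+\epsilon ww_t)=\int_{S_\epsilon}(\psi\circ T_\epsilon)\,s\,\Theta\det(I-\epsilon D^2s)\leq\int(\psi\circ T_\epsilon)\,s\,\Lambda.
\end{equation}
Let $m(\epsilon)=\int\psi(w_\epsilon-s)$, a bounded, locally Lipschitz function. The left side of \eqref{e:area} equals
\[
\int\psi s+m(\epsilon)-\epsilon m'(\epsilon)-\frac\epsilon2\int\psi_tw_\epsilon^2.
\]
For $\epsilon\leq\epsilon_0$, we have
\[
v(y,t)\leq w_\epsilon(y,t)^2\leq\rho^\alpha+\sup\{u(z):\dist(z,(y,t))\leq\sqrt{2\epsilon_0}+\rho\}.
\]
The last expression converges boundedly to $u(y,t)$ by upper semicontinuity, and $v\rightarrow u$ in $L^1_{\rm loc}$. Hence $\int\psi_tw_\epsilon^2=\int\psi_tv+o(1)$, uniformly for $\epsilon\leq\epsilon_0$.

We turn to the right side of \eqref{e:area}. Let $\Sigma$ be the set of all $(x+x',t)$ with $(x,t)\in\spt\psi$ and $|x'|\leq2$. On $S_\epsilon$, Taylor's theorem gives
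\[
\psi\circ T_\epsilon\leq\psi-\epsilon\nabla\psi\cdot\nabla s+C\epsilon^2|\nabla s|^2\chi_\Sigma.
\]
Using $0\leq\Lambda\leq1$, $s\nabla s=\nabla v/2$, and \eqref{e:energy}, we get
\[
\int(\psi\circ T_\epsilon)s\Lambda\leq\int\psi s-X(\epsilon)+\frac\epsilon2\int v\Delta\psi+\epsilon\int|\nabla\psi||\nabla s|\,s(1-\Lambda)+C\epsilon^2L.
\]
As $\psi$ is nonnegative and smooth, $|\nabla\psi|^2\lesssim\psi$. Put $\eta=L^{-1/4}$. By Young's inequality and \eqref{e:energy}, the term containing $|\nabla\psi|$ is at most $\eta X(\epsilon)+C\eta^{-1}\epsilon^2L$. Since $\int v(\Delta\psi+\psi_t)=\int\psi f$, we arrive at
\[
(1-\eta)\frac{X(\epsilon)}{\epsilon^2}\leq\frac{d}{d\epsilon}\frac{m(\epsilon)}{\epsilon}+\frac1{2\epsilon}\Big(\int\psi f+o(1)\Big)+CL^{5/4}
\]
for almost every $\epsilon\leq\epsilon_0$.

Integrate from $\epsilon_1$ to $\epsilon_0$. At the upper endpoint, $m(\epsilon_0)/\epsilon_0\lesssim L^{1/2}$. At the lower endpoint, testing the definition of $w_\epsilon(y,t)$ with $x=y+\epsilon\nabla s(y,t)$ gives
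\[
w_\epsilon-s\geq\tfrac12\epsilon|\nabla s|^2(1-C\epsilon\rho^{-5}).
\]
Hence $2m(\epsilon_1)/\epsilon_1\geq\int\psi|\nabla s|^2-o(1)$. Altogether,
\[
(1-\eta)Y+\int\psi|\nabla s|^2\leq\log(1/\epsilon_1)\int\psi f+o(L).
\]
In particular $Y\lesssim L$, so $\eta Y=o(L)$. This proves \eqref{E2}.
\end{proof}

\begin{proof}[Proof of \eqref{E3}]
Fix a point of $\spt\psi$. For small $\rho$, we have $\epsilon_1\leq1/(4A)\leq\epsilon_0$. When $\epsilon\leq1/(4A)$, we have $\epsilon g<2$ and $0<\Theta=1-\epsilon(g-h)+O(\epsilon^2A^2)$. For $|y|\leq1/4$, we have $J(y)=1+y+O(y^2)$ and $J'(y)=1+O(|y|)$. Thus, by \eqref{e:amgm},
\[
1-\Lambda^0\lesssim\epsilon^2A^2\quad\text{and}\quad\Lambda^0-\Lambda\geq\epsilon k(1-C\epsilon A)\quad\text{when }\epsilon\leq\frac1{4A}.
\]
For the remaining values of $\epsilon$, we use only $0\leq\Lambda\leq\Lambda^0\leq 1$. Lemma \ref{l:scalar} now gives
\[
\int_{\epsilon_1}^{\epsilon_0}(1-\Lambda)\frac{d\epsilon}{\epsilon^2}\geq D_ng-c_nh-\frac1{\epsilon_0}-C\epsilon_1A^2+k\Big(\log\frac1{\epsilon_1A}-C\Big).
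\]
Multiply by $2\psi s$ and integrate over space-time, noting that $sg=|\nabla s|^2$, $2sh=v_t$, and $2sk=f$. The quantities $\int\psi v_t=-\int\psi_tv$, $\int\psi f$, and $\epsilon_1A^2$ are bounded, and $1/\epsilon_0=o(L)$. This proves \eqref{E3}.
\end{proof}

The first half of the main theorem is now immediate.

\begin{proof}[Proof of Theorem \ref{main}(i)]
We first compare the constants. The inequality $(n+\frac12)\log(1+1/n)>1$ and the concavity of the square root give
\[
(1+1/n)^{n+1}>e\sqrt{1+1/n}\geq e+e(\sqrt2-1)/n>e+1/n.
\]
Hence $D_n>e-1$ and $\alpha_n<8/(2e+1)<5/4$.

Translate the pole to the origin. If $\udim\omega>n+\alpha_n$, choose $\alpha\in(\alpha_n,2)$ with $\udim\omega>n+\alpha$. By Lemma \ref{l:decay}, the Green function satisfies the hypotheses of Proposition \ref{p:order} with $\mu=\omega$. Thus $\alpha\leq\alpha_n$, which is a contradiction.
\end{proof}

\section{Leaky walls and domains of large dimension}\label{sec:example}

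We take $n=1$ until the last proof of this section. A \emph{wall} is a segment $\{x_0\}\times[a,b]$ with $a<b$. Suppose that a nonnegative temperature $V$ is defined next to one side of a wall and vanishes continuously on the wall, except perhaps at the endpoints. By odd reflection, $V$ is smooth up to that side for $a<t<b$. Its \emph{flux} on the side is
\[
g(t)=\lim_{d\downarrow0}V(x_0\pm d,t)/d,
\]
where the limit is locally uniform in $(a,b)$. The \emph{$q$-energy} of $V$ on the side is $\int_a^bg^q\,dt$. We will repeatedly use the temperature $\erf(|x|/2\sqrt t)$, which has initial value $1$, vanishes on $x=0$, and is at most $|x|/\sqrt{\pi t}$.

\subsection{Opening a wall}

The steady state $x_+$ has flux $1$ on the right side of the line $x=0$ and flux $0$ on the left. Remove the line during the times $0<t<1$ and restore it afterwards. The resulting solution is $x_++\Phi$, where $\Phi=0$ for $t\leq0$,
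\[
\Phi(x,t)=\EE(x+B_t)_+-x_+\quad\text{for }0<t\leq1,
\]
and $\Phi$ is continued for $t>1$ as the bounded temperature on each half-line that vanishes at $x=0$. The function $\Phi$ is even in $x$, is continuous except at $(0,1)$, and is a temperature off the line $x=0$. Moreover, $0\leq\Phi\leq\pi^{-1/2}$, and $\Phi_x(0+,t)=-1/2$ for $0<t<1$. Let $\gamma(t)=\Phi_x(0+,1+t)$ for $t>0$. After the wall is restored, the two fluxes are $1+\gamma$ and $\gamma$.

\begin{lemma}[one opening lowers the energy]\label{l:gap}
We have
\begin{equation}\label{e:gamma}
\gamma(t)=\frac1\pi\big(t^{-1/2}-\arctan t^{-1/2}\big)\leq\min\Big\{\frac{t^{-1/2}}{\pi},\frac{t^{-3/2}}{3\pi}\Big\}.
\end{equation}
Furthermore, there exists $q\in(1,2)$ such that
\[
\Psi(q):=\int_0^\infty\big(\gamma^q+(1+\gamma)^q-1\big)\,dt<1.
\]
\end{lemma}

\begin{proof}
The derivative of the odd extension of $\Phi(\cdot,1)|_{(0,\infty)}$ is $2\pi^{-1/2}\delta_0-\PP(B_1>|x|)\,dx$. Hence, with $B'$ an independent copy of $B$,
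\[
\gamma(t)=2\pi^{-1/2}(4\pi t)^{-1/2}-\PP(B_1>|B'_t|).
\]
The last term is the standard Gaussian measure of a planar sector of angle $2\arctan t^{-1/2}$. This gives \eqref{e:gamma}. It follows that $\Psi$ is finite on $(2/3,2)$ and may be differentiated under the integral sign.

Substitute $t=\cot^2\phi$ with $0<\phi<\pi/2$. Then $\gamma=(\tan\phi-\phi)/\pi$ and $t\,d\gamma=d\phi/\pi$. Integration by parts, in which the boundary terms vanish by \eqref{e:gamma}, gives $\int_0^\infty\gamma\,dt=1/2$. Thus $\Psi(1)=1$. In the same way,
\[
\Psi'(1)=\int_0^\infty\big(\gamma\log\gamma+(1+\gamma)\log(1+\gamma)\big)dt=\frac1\pi\int_0^{\pi/2}\big(2+\log\gamma+\log(1+\gamma)\big)d\phi.
\]
Observe that $1+\gamma=|\tan\phi'-\phi'|/\pi$, where $\phi'=\pi-\phi$. Also, on $(0,\pi)$,
\[
0<\sin\phi-\phi\cos\phi=\int_0^\phi x\sin x\,dx\leq\phi^3/3.
\]
Since $\int_0^\pi\log|\cos\phi|\,d\phi=-\pi\log2$, we conclude that
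\begin{align*}
\Psi'(1)&=1+\frac1\pi\int_0^\pi\log\frac{\sin\phi-\phi\cos\phi}{\pi|\cos\phi|}\,d\phi\\
&\leq1+\log\frac2\pi+3\log\pi-3-\log3=\log\frac{2\pi^2}{3e^2}<0.\qedhere
\end{align*}
\end{proof}

Fix this value of $q$ for the rest of the section. The opening removes one unit of energy while it lasts, and Lemma \ref{l:gap} says that less than one unit is added afterwards. To exploit this next to an existing wall, we put a second wall in front of it and open the second wall many times.

\begin{lemma}[leaky wall]\label{l:pattern}
There exist $\theta\in(0,1)$, positive integers $R<M$ and $T$, and a finite union $\Pi\subset\{R\}\times[0,T]$ of walls with integer endpoints with the following property. Let $V$ be a temperature in $((0,M)\times(0,T))\setminus\Pi$ that satisfies $0\leq V(x,t)\leq x$ and vanishes continuously on $\Pi$ away from the endpoints. Then the total $q$-energy of $V$ on both sides of $\Pi$ and on the right side of $\{0\}\times[0,T]$ is at most $\theta T$.
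\end{lemma}

\begin{proof}
By Lemma \ref{l:gap} and dominated convergence, there are $\lambda\in(1,2)$ and $\delta>0$ such that
\begin{equation}\label{e:lambda}
\int_0^\infty\big((\lambda\gamma)^q+(1+\lambda\gamma)^q-1\big)\,dt\leq1-3\delta.
\end{equation}
We will choose large integers $p,R,T_0,N,M$, in that order. Put $T_j=T_0+jp$, $T=T_N$, $\kappa=M/(M-R)$, and
\[
\Pi=\{R\}\times\Big([0,T]\setminus\bigcup_{j=0}^{N-1}(T_j,T_j+1)\Big).
\]
Writing $\xi=x-R$, define the barrier
\[
\overline V(x,t)=\xi_++R\erf\frac{|\xi|}{2\sqrt t}+\lambda\sum_{j=0}^{N-1}\Phi(\xi,t-T_j).
\]
It is a nonnegative temperature off the line $x=R$, and it vanishes on $\Pi$ away from the endpoints. Require $T_0$ to be so large that $R/\sqrt{\pi T_0}\leq\min\{p^{-3/2},1/R\}$. For $T_j<t<T_{j+1}$, the error function and the earlier openings contribute
\[
e(t)=\frac{R}{\sqrt{\pi t}}+\lambda\sum_{i<j}\gamma(t-T_i-1)
\]
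to each one-sided slope of $\overline V$ at $x=R$. By \eqref{e:gamma},
\[
e(t)\leq p^{-3/2}+\frac{2}{3\pi}\sum_{l\geq1}(lp-1)^{-3/2}\leq3p^{-3/2}\quad\text{when }p\geq2.
\]
During an opening, the jump of $\overline V_x$ across $x=R$ is $1-\lambda+2e(t)$, which is negative when $p$ is large. Hence $\overline V$ is a supertemperature off $\Pi$. Its initial value is $\xi_++R\geq x$, and $\kappa\overline V(M,t)\geq M$. The maximum principle yields $V\leq\kappa\overline V$.

In particular, $V(R,t)\leq2\kappa$. A second comparison, in the strip $0<x<R$, gives
\[
V/\kappa\leq 2x/R+R\erf(x/2\sqrt t).
\]
Thus, the flux of $V/\kappa$ on $x=0$ is at most $2/R+R/\sqrt{\pi t}$, which is at most $3/R$ for $t\geq T_0$.

We now add up the energy of $V/\kappa$. During $(0,T_0)$, all three fluxes are at most $2+R/\sqrt{\pi t}$. Since $q<2$, they contribute at most a constant $C(R,T_0)$. At time $T_j+1+t$ with $0<t<p-1$, the two fluxes on $\Pi$ are at most $1+\lambda\gamma(t)+3p^{-3/2}$ and $\lambda\gamma(t)+3p^{-3/2}$. We have $(a+b)^q\leq a^q+2b(2+a)$ for $a\geq0$ and $0\leq b\leq1$. By \eqref{e:lambda}, the energy during $(T_j,T_{j+1})$ is therefore at most
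\[
(p-1)+(1-3\delta)+Cp^{-1/2}+p(3/R)^q,
\]
where $C$ is absolute. Choose $p$ and then $R$ so that this is at most $p-\delta$, and fix $T_0$. For large $N$, the total $C(R,T_0)+N(p-\delta)$ is less than $T$. Finally, choose $M$ so large that it remains less than $T$ after multiplication by $\kappa^q$.
\end{proof}

\subsection{Fences}

Let $I=\{0\}\times[0,1]$.

\begin{definition}
A \emph{fence} is a finite union $E\subset(-1,1)\times[0,1]$ of walls with rational initial and final times such that $I\subset E$. For $0<t\leq 1$, let $U_E(x,t)$ be the probability that $(x+B_{t'},t-t')\notin E$ for all $0\leq t'\leq t$. This is the bounded temperature off $E$ with initial value $1$ and boundary value $0$ on $E$. Let $\En(E)$ be the sum of the $q$-energies of $U_E$ over both sides of all components of $E$.
\end{definition}

If $\{x_0\}\times[a,b]$ is a component of $E$, then discarding the other walls gives
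\begin{equation}\label{e:domination}
U_E(x,t)\leq\frac{|x-x_0|}{\sqrt{\pi(t-a)}}\quad\text{for }a<t\leq b.
\end{equation}
Since $q<2$, it follows that $\En(E)<\infty$.

\begin{lemma}[fences of small energy]\label{l:fence}
The infimum of $\En(E)$ over all fences is zero.
\end{lemma}

\begin{proof}
Let $E$ be a fence and let $\eta>0$. We carry out the following construction on every side of every component $\{x_0\}\times[a,b]$ of $E$. Let $g$ be the flux of $U_E$ on the side. Choose rational numbers $a<a'<b'<b$ such that the energy on the side at times outside $[a',b']$ is less than $\eta$. For a small rational $\epsilon>0$, put $t_j=a'+j\epsilon^2T$. For each $j\geq0$ with $t_j<b'$, consider the images of the box $(0,M)\times(0,T)$ and of $\Pi$ under the map
\[
\phi_j(x,t)=(x_0\pm\epsilon x,\,t_j+\epsilon^2t),
\]
where the sign corresponds to the side. Let $E'$ be the union of $E$ and all of these copies of $\Pi$.

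When $\epsilon$ is small, the boxes are disjoint from each other and from $E$, the set $E'$ is a fence, and
\[
U_{E'}\leq U_E\leq(g(t_j)+\eta)|x-x_0|\quad\text{in the $j$-th box}.
\]
Lemma \ref{l:pattern} applies to $(U_{E'}\circ\phi_j)/(\epsilon(g(t_j)+\eta))$. Thus, the energy of $U_{E'}$ in the $j$-th box is at most $\theta(g(t_j)+\eta)^q\epsilon^2T$. On the rest of the side, $U_{E'}\leq U_E$ bounds the energy by $\eta$. As $\epsilon\downarrow0$, the Riemann sums converge, and we obtain
\[
\inf\En\leq\sum_{\text{sides of }E}\Big(\eta+\theta\int_a^b(g+\eta)^q\,dt\Big).
\]
Letting $\eta\downarrow0$ gives $\inf\En\leq\theta\,\En(E)$ for every fence $E$. Since $\theta<1$ and the infimum is finite, it is zero.
\end{proof}

Given a fence $E$, we consider small numbers $r>0$ such that $1/r$ is an integer multiple of a common denominator of the times defining $E$. Cut $E$ into nonoverlapping walls $\{x_i\}\times[t_i,t_i+r^2]$, and define the parabolic similarities
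\[
S_i(x,t)=(x_i+rx,\,t_i+r^2t).
\]
Thus $E=\bigcup_iS_iI$. Put
\[
N_i=S_i([-2,2]\times[-1,1])\quad\text{and}\quad\mathcal D=\{(x,t):|x|\geq2\text{ or }t\leq-1\}.
\]
For small $r$, each $N_i$ is disjoint from $\mathcal D$. For $z\in\mathcal D$, let $P_i(z)$ be the probability that the particle started at $z$ enters $N_i$ strictly before it hits $E$.

\begin{lemma}[entrance probabilities]\label{l:entrance}
There is an absolute constant $C_0$ such that for every fence $E$,
\[
\limsup_{r\downarrow0}\ \sup_{z\in\mathcal D}\ r^{-2(q-1)}\sum_iP_i(z)^q\leq C_0\,\En(E).
\]
\end{lemma}

\begin{proof}
All implicit constants in this proof are absolute. Let $u_z$ be the density of the particle started at $z\in\mathcal D$ and killed on $E$. By \eqref{e:kernel}, we have $u_z\leq\Gamma(\cdot-z)\lesssim1$ on $[-\frac32,\frac32]\times[-\frac12,1]$. Since $U_E\gtrsim1$ on $\{\pm\frac32\}\times(0,1]$, the maximum principle gives
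\[
u_z\lesssim U_E\quad\text{on }[-\tfrac32,\tfrac32]\times(0,1].
\]

Take $r$ so small that distinct lines containing walls of $E$ are more than $3r$ apart. The particle enters $N_i$ either at time $t_i-r^2$ or through one of the sides $x=x_i\pm2r$. In the second case, with probability bounded below, it stays within distance $r$ of that side until time $t_i+r^2$, and so it survives until then. Hence
\begin{equation}\label{e:entrance}
P_i(z)\lesssim\sum_\pm\int_{|x-x_i|<3r}u_z(x,t_i\pm r^2)\,dx.
\end{equation}

Fix a component $\{x_0\}\times[a,b]$ of $E$, with fluxes $g_+$ and $g_-$. For its first two pieces, \eqref{e:entrance} gives $P_i(z)\lesssim r$. These pieces contribute $O(r^q)$, which is $o(r^{2(q-1)})$ because $q<2$. For the other pieces, \eqref{e:entrance} gives $P_i(z)\lesssim r^2G_i$, where
\[
G_i=\max_\pm\ \sup_{0<|x-x_0|<3r}\frac{U_E(x,t_i\pm r^2)}{|x-x_0|}.
\]
Consider the step function that equals $G_i$ on $[t_i,t_i+r^2)$ and vanishes on $[a,a+2r^2)$. As $r\downarrow0$, it converges to $\max\{g_+,g_-\}$ pointwise on $(a,b)$. By \eqref{e:domination}, it is bounded by a constant times $(t-a)^{-1/2}$. Dominated convergence gives
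\[
\sum_ir^2G_i^q\rightarrow\int_a^b\max\{g_+,g_-\}^q\,dt.
\]
Sum over the components of $E$.
\end{proof}

\subsection{The self-similar boundary}

By Lemma \ref{l:fence}, we can fix a fence $E$ with $C_0\En(E)<1/2$. Let $\ell$ be the number of lines that contain walls of $E$, and let $Q=[-1,1]\times[0,1]$. By Lemma \ref{l:entrance}, we can then fix $r<1/\ell$ so small that the rectangles $S_iQ$ lie in $Q$ and have disjoint interiors, each $N_i$ is disjoint from $\mathcal D$, and
\begin{equation}\label{e:contraction}
\sum_iP_i(z)^q\leq\tfrac12r^{2(q-1)}\quad\text{for all }z\in\mathcal D.
\end{equation}
Let $K\subset Q$ be the nonempty compact set such that $K=\bigcup_iS_iK$. For a word $w=i_1\cdots i_k$, write $S_w=S_{i_1}\cdots S_{i_k}$. Because $I\subset E=\bigcup_iS_iI$, the sets $\bigcup_{|w|=k}S_wI$ increase with $k$. They converge to $K$ in the Hausdorff distance, so
\[
I\subset E\subset K.
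\]
Let $\mu^z$ denote the distribution of the first point of $K$ hit by the particle started at $z$.

\begin{lemma}[decay of moments]\label{l:moments}
For all $k\geq0$,
\[
Z_k:=\sup_{z\in\mathcal D}\sum_{|w|=k}\mu^z(S_wK)^q\leq2^{-k}r^{2k(q-1)}.
\]
\end{lemma}

\begin{proof}
Clearly $Z_0\leq1$. Fix $z\in\mathcal D$ and an index $i$. Let $\nu_i$ be the distribution of the first entrance point of the particle into $N_i$, on the event that this entrance occurs strictly before $E$ is hit. Then $\nu_i$ has mass $P_i(z)$ and is carried by $S_i\mathcal D$.

Suppose that the first hit of $K$ lies in $S_iS_wK$. Before this hit, the particle enters $N_i$ without having met $E\subset K$. After the entrance, its first hit of $S_iK$ lies in $S_iS_wK$. The strong Markov property and Brownian scaling give
\[
\mu^z(S_iS_wK)\leq\int\mu^{S_i^{-1}\zeta}(S_wK)\,d\nu_i(\zeta).
\]
By H\"older's inequality, $\sum_{|w|=k}\mu^z(S_iS_wK)^q\leq P_i(z)^qZ_k$. Summing over $i$ and using \eqref{e:contraction}, we get $Z_{k+1}\leq\frac12r^{2(q-1)}Z_k$.
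\end{proof}

It remains to add the other space variables and to check regularity.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Choose $\sigma>0$ with $r^{-\sigma(q-1)}<2$. This choice does not involve $n$. Given $n\geq1$, let $K_n=\RR^{n-1}\times K$, let $z=(0,-1)\in\RR^n\times\RR$, and let $\mu$ be the distribution of the first point of $K_n$ hit by the particle started at $z$.

The first $n-1$ coordinates of the particle are independent of the last one, and at least one unit of time passes before $K_n$ is hit. Thus, for every cube $\mathcal C\subset\RR^{n-1}$ of side length $r^k$,
\[
\mu(\mathcal C\times S_wK)\leq r^{k(n-1)}\mu^{(0,-1)}(S_wK).
\]
Let $\mathcal F_k$ consist of the sets $\mathcal C\times S_wK$, where $|w|=k$ and $\mathcal C$ runs over a grid of half-open cubes of side length $r^k$. For fixed $w$, the measures of these sets add up to $\mu^{(0,-1)}(S_wK)$. Hence Lemma \ref{l:moments} gives
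\[
\sum_{G\in\mathcal F_k}\mu(G)^q\leq r^{k(n-1)(q-1)}Z_k\leq2^{-k}r^{k(n+1)(q-1)}.
\]
The rectangles $S_wQ$ with $|w|=k$ have disjoint interiors, so a set of diameter at most $r^k$ meets a bounded number of members of $\mathcal F_k$. By Lemma \ref{l:moment}, $\mu\ll\Haus^{n+1+\sigma}$.

Let $\Omega$ be the component of $((-3,3)^n\times(-2,2))\setminus K_n$ that contains $z$. The restriction of $\omega^z_\Omega$ to $K_n$ is at most $\mu$. It is nonzero, because with positive probability the particle reaches $\RR^{n-1}\times I$ before it leaves the box. Therefore, every Borel set that carries $\omega^z_\Omega$ has positive $\Haus^{n+1+\sigma}$ measure, and $\udim\omega^z_\Omega\geq n+1+\sigma$.

Finally, we locate the irregular points. The open face of the box at $t=-2$ is not part of the essential boundary, and all other points of $\partial\Omega$ on the boundary of the box are regular. Let $\zeta\in K$, and choose a sequence $i_1,i_2,\dots$ such that $\zeta\in S_{i_1\cdots i_k}K$ for every $k$. Let $\tau_k\in[0,1]$ be the time coordinate of $S_{i_1\cdots i_k}^{-1}\zeta$. Whenever $\tau_k\leq1-r^2$, the particle started at $\zeta$ hits the wall $S_{i_1\cdots i_k}I\subset K$ at a time in $(0,r^{2k}]$ with probability at least $c(r)>0$. If this happens for infinitely many $k$, then Blumenthal's zero-one law shows that every point of $\partial\Omega$ in $\RR^{n-1}\times\{\zeta\}$ is regular.

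Otherwise, since $\tau_k\leq t_{i_{k+1}}+r^2$, we have $t_{i_k}=1-r^2$ for all large $k$. At most $\ell$ indices satisfy $t_i=1-r^2$. Let $K'$ be the set of points of $K$ that have an address consisting only of these indices. Each bounded part of $\RR^{n-1}\times K'$ is covered by $O(\ell^kr^{-k(n-1)})$ sets of diameter $O(r^k)$. Since $\ell r<1$, it follows that $\Haus^n(\RR^{n-1}\times K')=0$. All irregular points of the essential boundary lie in the countable union $\bigcup_w\RR^{n-1}\times S_wK'$, which is $\Haus^n$ null and hence polar.
\end{proof}

\section{Comparison of the harmonic and caloric constants}\label{sec:constants}

Recall that $\beta_n$ is defined using domains whose irregular essential boundary points form a polar set. Theorem \ref{main}(i) holds without that restriction, and the domains in Theorem \ref{main}(ii) satisfy it. Consequently, the following bounds are valid whether or not the restriction is included in the definition. We use the inequality $\beta_n\leq b_n$ from \cite[\S6]{BG} and the values $b_1=b_2=1$.

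\begin{corollary}\label{c:constants}
For all $n\geq1$,
\[
0.757<2-\frac{8}{2e+1}<2-\alpha_n\leq\beta_n\leq\min\{b_n,1-\sigma\}.
\]
In particular,
\[
\frac67\leq\beta_1<b_1=1\quad\text{and}\quad\frac{22}{27}\leq\beta_2<b_2=1.
\]
\end{corollary}

Thus, with one or two space variables, a boundary that varies in time can support caloric measure of strictly larger dimension than any stationary boundary can. Our argument relies on the flat boundary being extremal for harmonic measure, which is false when $n\geq3$. We leave the remaining dimensions open.

\begin{question}
Is $\beta_n<b_n$ for every $n\geq3$? What is the value of $\beta_1$?
\end{question}

\end{document}
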